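\documentclass[10pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\SV}{\mathcal{SV}}
\newcommand{\eps}{\varepsilon}
\newcommand{\err}{\mathrm{err}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Optimal Private Multiplicative Weights\\ for Convex Minimization Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Many statistical tasks ask for the minimizer of a convex loss averaged over a sensitive dataset, and one dataset often has to serve many such tasks. Ullman (PODS 2015) showed that exponentially many of them can be solved with differential privacy.

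We determine how much data this takes. For $k$ adaptively chosen Lipschitz losses in dimension $d$, over a data universe $\cX$ that is not too small, we prove upper and lower bounds that match up to a constant factor. They are tight simultaneously in $k$, $d$, $|\cX|$, the error $\alpha$, the strong convexity, and both privacy parameters. In particular, \emph{pure} differential privacy is achievable in every dimension with
\[
n=O\left(\frac{\log|\cX|}{\eps\alpha^2}\,\log\Big(2+\frac{k\alpha^2}{\log|\cX|}\Big)\right)
\]
records. This is new even for linear queries, where the rate $1/\alpha^2$ under pure privacy was obtained only recently, and only for queries given in advance.
\end{abstract}

\section{Introduction}

Let $D=(x_1,\dots,x_n)$ be a dataset of records from a finite universe $\cX$. A \emph{convex minimization (CM) query} is given by a convex set $\Theta\subseteq\R^d$ and a loss $\ell(\theta;x)$ that is convex in $\theta$. It asks for a point of $\Theta$ whose average loss on $D$ is within $\alpha$ of the minimum. Regression and support vector machines are typical examples. We study how large $n$ must be to answer $k$ such queries, chosen one after another by an analyst, with $(\eps,\delta)$-differential privacy~\cite{DMNS06}.

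Ullman~\cite{Ull15} extended the private multiplicative weights mechanism of Hardt and Rothblum~\cite{HR10} from linear queries to CM queries. For Lipschitz losses on the unit ball, he showed that
\[
n=\tilde O\left(\frac{\sqrt{\log|\cX|}\cdot\max\{\sqrt d,\log k\}}{\eps\alpha^2}\right)
\]
records suffice, up to factors polylogarithmic in $1/\delta$. Feldman, Guzm\'an and Vempala~\cite{FGV17} made the dependence on $d$ polylogarithmic. Ghazi, Kamath, Kumar, Manurangsi, Meka and Zhang~\cite{GKKMMZ24} removed it, at the price of a factor of roughly $\log(kn)$ in place of $\log k$.

Two gaps remained. First, the rate $1/\alpha^2$ required $\delta>0$. For pure privacy ($\delta=0$), the best online bound we know of grows as $1/\alpha^3$, even for linear queries. Fitzsimons~\cite{Fit26} and Zou~\cite{Zou26} recently reached $1/\alpha^2$, answering a question of Nikolov and Ullman~\cite{NU21}, but they treat a list of linear queries that is known in advance. Second, the known lower bounds for many queries~\cite{Har11,BUV14,LT24} concern linear queries and match the upper bounds only in part of the range of $k$. In this work we close both gaps.

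\subsection{Our Results}

Let $\cL_{d,\sigma}$ be the family of CM queries with the following properties.
\begin{itemize}
\item Bounded. $\Theta$ is a nonempty compact convex subset of the Euclidean unit ball in $\R^d$.
\item Lipschitz. $\|\nabla\ell(\theta;x)\|\le1$ for all $\theta\in\Theta$ and $x\in\cX$.
\item $\sigma$-Strongly convex. $\ell(\theta';x)\ge\ell(\theta;x)+\ip{\nabla\ell(\theta;x)}{\theta'-\theta}+\frac\sigma2\|\theta'-\theta\|^2$ on $\Theta$. The case $\sigma=0$ is ordinary convexity.
\end{itemize}
Throughout, $|\cX|\ge2$, $0<\alpha,\eps\le1$, $0\le\delta\le1/e$ and $0\le\sigma\le1/2$. Logarithms are natural and $\log(1/0)=\infty$. Define
\[
\gamma=\sqrt{\alpha\max\{\alpha,\sigma\}},\qquad T=\frac{\log|\cX|}{\gamma^2},\qquad h=\min\{kd,\ \log|\cX|,\ \log(1/\delta)\},
\]
\begin{equation}\label{eq:N}
N=\frac{\sqrt h}{\eps\gamma}\cdot\min\left\{\sqrt{kd},\ \sqrt T\,\log\Big(2+\frac kT\Big)\right\}.
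\end{equation}
For convex losses $\gamma$ is simply $\alpha$.

\begin{theorem}\label{thm:main}
Fix a failure probability $0<\beta\le10^{-3}$.
\begin{enumerate}
\item If $n\ge C_\beta N$, there is an $(\eps,\delta)$-differentially private algorithm that is $(\alpha,\beta)$-accurate for $k$ adaptively chosen queries from $\cL_{d,\sigma}$. Here $C_\beta$ depends only on $\beta$.
\item Suppose $\gamma\le1/400$, $\delta\le(\eps/\log|\cX|)^2$ and $|\cX|\ge(\log(2k)/\gamma^2)^2$. Then every such algorithm needs $n=\Omega(N)$, even if it receives all the queries in advance.
\end{enumerate}
\end{theorem}

Table~\ref{tab} unpacks~\eqref{eq:N}. Once $kd\ge T$, the dimension is irrelevant. The number of queries is then also irrelevant until it exceeds $T$, so the usual factor $\log k$ is not the right one. Strong convexity replaces $\alpha^2$ by $\sigma\alpha$ without any smoothness assumption, whereas the corresponding result of~\cite{GKKMMZ24} assumes smoothness.

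\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.9}
\begin{tabular}{|l|c|c|}
\hline
Regime & $\delta=0$ & $\log(1/\delta)\le\min\{kd,\log|\cX|\}$\\ \hline
$kd\le\log|\cX|$ & $\frac{kd}{\eps\gamma}$ & $\frac{\sqrt{kd\log(1/\delta)}}{\eps\gamma}$\\ \hline
$\log|\cX|\le kd\le T$ & $\frac{\sqrt{kd\log|\cX|}}{\eps\gamma}$ & $\frac{\sqrt{kd\log(1/\delta)}}{\eps\gamma}$\\ \hline
$kd\ge T$ & $\frac{\log|\cX|}{\eps\gamma^2}\log\big(2+\frac kT\big)$ & $\frac{\sqrt{\log|\cX|\log(1/\delta)}}{\eps\gamma^2}\log\big(2+\frac kT\big)$\\ \hline
\end{tabular}
\caption{The number of records necessary and sufficient for $k$ CM queries, up to constant factors, under the hypotheses of Theorem~\ref{thm:main}. For smaller $\delta$ the pure bound is optimal.}
\label{tab}
\end{table}

The upper bound in the last row holds in every regime, and Theorem~\ref{thm:pmw} gives its dependence on $\beta$. It improves each of the many-query bounds in~\cite[Table 1]{Ull15}, including the one for generalized linear models. The theorem also applies to linear queries, which ask for the average of a function $q:\cX\to[-1,1]$.

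\begin{corollary}\label{cor:linear}
Theorem~\ref{thm:main} holds for answering $k$ adaptively chosen linear queries to within additive error $\alpha$, with $d=1$ and $\gamma=\alpha$.
\end{corollary}

Some lower bound on $|\cX|$ is needed in part 2. Adding Laplace noise to the histogram answers any number of queries with $O(|\cX|/(\eps\gamma))$ records. We do not determine the optimal bound for such small universes.

\subsection{Techniques}

Like~\cite{HR10,Ull15}, our main algorithm keeps a public distribution on $\cX$. It answers a query from this distribution if a private test allows it, and otherwise performs a multiplicative update. As in~\cite{Ull15}, the first-order optimality condition turns a bad answer into a linear discrepancy. As in~\cite{FGV17,GKKMMZ24}, we measure the discrepancy on the gradient, and as in~\cite{GKKMMZ24}, the update uses the gradient plus Gaussian noise. A moment calculation shows that this update needs no clipping and loses no logarithmic factor.

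For privacy we use a principle due to Zou~\cite{Zou26}. Suppose the log-likelihood of every transcript, as a function of the histogram, has second derivative bounded below. Then a rare Laplace perturbation of the histogram makes the algorithm purely private. Zou applies this to an algorithm that selects from a known list of queries in each of a small number of rounds. An online algorithm instead looks at the data at least $k$ times, and the second derivative must not grow in proportion to $k$.

Our main new tool is a sparse vector algorithm with this property. It compares a running sum of exponential weights with a heavy-tailed random threshold. The probability of an entire run of accepted queries then has a closed form, whose curvature does not depend on the length of the run. To replace $\log k$ by $\log(2+k/T)$, we pass each query through a cascade of such tests. Later levels are more precise and catch the mistakes of earlier ones. They are affordable because they reject geometrically less often. The same tool gives the optimal bounds in low dimension, where it checks the answers of a single-query solver and avoids a union bound.

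The lower bound is one fingerprinting argument that covers every entry of Table~\ref{tab}. The queries reveal approximate Hadamard coefficients of the means of many independent groups of records, and this is enough to trace the records.

\subsection{Connection to Other Work}

Repeated use of sparse vector to remove a union bound appears in offline query release in~\cite{SU16,GZ21,GKM21}, and these papers inspired our cascade. Dagan and Kur~\cite{DK22} remove the union bound online using bounded noise, for $\delta>0$. These works do not reach logarithmic dependence on $k$. Sparse vector with Gumbel noise~\cite{CNN23} is related to a single level of our test. Nikolov and Tang~\cite{NT26} study adaptive linear queries from a different angle, competing with the best factorization mechanism up to polylogarithmic factors.

Our lower bound combines known ideas: correlation attacks~\cite{BUV14,DSSUV15,BSU17}, replication of records to gain the factor $\sqrt{\log(1/\delta)}$~\cite{SU16}, reconstruction from Hadamard queries~\cite{DY08}, and composition of fingerprinting with reconstruction~\cite{BUV14,LT24}. For $k\ge T^{1+\Omega(1)}$ it gives the rate known for linear queries from~\cite{Har11,LT24}. For $k=1$ and $d\le\log|\cX|$, Theorem~\ref{thm:main} agrees with the single-query rates of~\cite{BST14}.

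\section{Preliminaries}

\subsection{Datasets, Histograms, and Differential Privacy}

We identify a dataset with its histogram $D\in\R^\cX$, the empirical distribution of its $n$ records. Two datasets are \emph{adjacent} if they differ in one record, in which case $\|D-D'\|_1\le2/n$. For a function $f$ on $\cX$ and any $z\in\R^\cX$, write $f(z)=\sum_xz(x)f(x)$. Unmarked norms are Euclidean.

\begin{definition}[\cite{DMNS06}]
An interactive algorithm is \emph{$(\eps,\delta)$-differentially private} if, for every analyst, all adjacent $D,D'$ and every set $S$ of transcripts, $\Pr_D[S]\le e^\eps\Pr_{D'}[S]+\delta$.
\end{definition}

It suffices to consider deterministic analysts. For datasets differing in $r$ records, the definition gives the \emph{group privacy} bound $\Pr_D[S]\le e^{r\eps}(\Pr_{D'}[S]+r\delta)$.

\subsection{CM Queries and Accuracy}

Write $\ell_D(\theta)=\sum_xD(x)\ell(\theta;x)$ and $\err_\ell(D,\theta)=\ell_D(\theta)-\min_{\theta'\in\Theta}\ell_D(\theta')$.

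\begin{definition}
An algorithm is \emph{$(\alpha,\beta)$-accurate for $k$ queries} if, for every dataset $D$ and every analyst, with probability at least $1-\beta$ all $k$ answers have error at most $\alpha$. The analyst may know $D$, and may choose each query, including its domain, after seeing the transcript so far.
\end{definition}

We write the proofs for differentiable losses. For losses that are only convex and $1$-Lipschitz near $\Theta$, use subgradients. In Figure~\ref{fig:pmw} these should be chosen to satisfy~\eqref{eq:opt}, which is possible by the subdifferential sum rule.

\subsection{Curvature and Slope of a Transcript}

We first design \emph{procedures}, which take a vector $z\in\R^\cX$ as input and publish messages while interacting with the analyst. The answers are functions of the transcript $y$ of queries and messages. For a fixed deterministic analyst, let $p_z(y)$ be the density of the transcript with respect to a measure that does not depend on $z$. Transcripts that are impossible for all $z$ are discarded.

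\begin{definition}
A procedure has \emph{curvature} $\Lambda$ if, for every analyst and every $y$, the function $z\mapsto p_z(y)$ is positive, bounded and $C^2$ on $\R^\cX$, and its second derivative in every direction $v$ satisfies
\[
\partial_v^2\log p_z(y)\ge-\Lambda\|v\|_1^2.
\]
It has \emph{slope} $\Gamma$ if $|\log p_D(y)-\log p_{D'}(y)|\le\Gamma\|D-D'\|_1$ for every analyst, every $y$, and all histograms $D,D'$. In this case it need only be defined on histograms.
\end{definition}

Slope $\Gamma$ immediately gives $(2\Gamma/n,0)$-differential privacy. Curvature is converted to privacy in Section~\ref{sec:privacy}.

Fixing $y$ fixes every query and every public quantity. In our procedures $p_z(y)$ is then a product of explicit factors, and the curvatures or slopes of the factors add. For example, let $f$ be a public map from $\cX$ to the unit ball. Publishing $f(z)$ plus a public shift and $\mathcal N(0,\varsigma^2I)$ noise contributes curvature $1/\varsigma^2$, in any dimension, because $\|f(v)\|\le\|v\|_1$.

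\section{Online Private Multiplicative Weights for CM Queries}

This section proves the dimension-free upper bound.

\subsection{An Online Sparse Vector Algorithm with Small Curvature}

A \emph{test} is a real function $\phi$ of the input that is $1$-Lipschitz with respect to $\|\cdot\|_1$. It is \emph{$\kappa$-smooth} if it is $C^2$ on $\R^\cX$ and $0\le\partial_v^2\phi\le\|v\|_1^2/\kappa$. If $f$ maps $\cX$ to the unit ball and $c$ is a fixed vector, then
\begin{equation}\label{eq:smooth}
\phi(z)=\sqrt{\kappa^2+\|f(z)-c\|^2}
\end{equation}
is a $\kappa$-smooth test.

The procedure $\SV$ in Figure~\ref{fig:sv} receives tests one at a time and accepts or rejects each. Its thresholds are secret. The calling procedure may use its input and the transcript in any way, but it has no other access to the thresholds.

\begin{figure}[ht]
\begin{framed}
\noindent Input: $z$, integers $1\le R\le K$, and parameters $\kappa>0$ and $0<\beta\le1/2$.

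\smallskip\noindent Let $J=\lfloor\log_2R\rfloor$. For $j\ge0$ define
\[
R_j=\lceil R2^{-j}\rceil,\qquad a_j=\kappa\big(3-(4/5)^j\big),\qquad w_j^-=\frac{\beta2^{-j}R_j}{64K},\qquad w_j^+=\frac{2^{j+4}}{\beta},\qquad \lambda_j=\frac{\log(w_j^+/w_j^-)}{a_{j+1}-a_j}.
\]
Each level $j=0,\dots,J$ works in \emph{epochs}. An epoch begins by setting $W_j=0$ and drawing a fresh threshold $\tau_j\ge0$ with $\Pr[\tau_j\ge t]=(1+t)^{-2}$.

\smallskip\noindent On receiving a test $\phi$, for $j=0,\dots,J$ in order:
\begin{enumerate}
\item Add the weight $w=w_j^-\exp\big(\lambda_j(\phi(z)-a_j)\big)$ to $W_j$.
\item If $W_j>\tau_j$, publish ``rejected at level $j$'', end this level's epoch, and skip the remaining levels. Otherwise $\phi$ \emph{passes} level $j$.
\end{enumerate}
If $\phi$ passes every level, publish ``accepted''.

\smallskip\noindent Stop after $K$ tests or $R$ rejections in total. \emph{Abort} if a level $j\ge1$ makes $R_j$ rejections.
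\end{framed}
\vspace{-4mm}
\caption{The procedure $\SV(K,R,\kappa,\beta)$.}
\label{fig:sv}
\end{figure}

\begin{theorem}\label{thm:sv}
Let $L=\log(2K/(R\beta))$.
\begin{enumerate}
\item On input $D$, with probability at least $1-\beta$, $\SV$ does not abort, every accepted test has $\phi(D)\le3\kappa$, and fewer than $R/2$ rejected tests have $\phi(D)\le2\kappa$.
\item $\SV$ contributes slope $O(RL/\kappa)$.
\item If all tests are $\kappa$-smooth, $\SV$ contributes curvature $O(RL^2/\kappa^2)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We have $2\kappa=a_0<a_1<\dots<3\kappa$. Also $R_j\le2R2^{-j}$ for $j\le J$, $R_j\le2R_{j+1}$, and $R_{J+1}=1$. Level $j$ uses at most $R_j$ epochs. At that level, a test with $\phi(z)\le a_j$ has weight at most $w_j^-$, and a test with $\phi(z)>a_{j+1}$ has weight greater than $w_j^+$.

\emph{Part 1.} Let $A_j$ count the tests with $\phi(D)\le a_j$ that are rejected at level $j$. Suppose a test of weight $w$ reaches level $j$ and raises its sum from $W^-$ to $W=W^-+w$. Given the past, the threshold has its original law conditioned on $\tau_j\ge W^-$. So the test is rejected with probability
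\[
1-\Big(\frac{1+W^-}{1+W}\Big)^2\le2w.
\]
Hence $\E A_j\le2Kw_j^-$, and Markov's inequality gives $\Pr[A_j\ge R_j/8]\le\beta2^{-j}/4$.

Let $B_j$ count the tests with $\phi(D)>a_{j+1}$ that pass level $j$. An epoch with threshold $\tau$ contains at most $\tau/w_j^+$ of them. Since $\E\tau=1$, we get $\E B_j\le R_j/w_j^+$, and so $\Pr[B_j\ge R_{j+1}/2]\le4/w_j^+=\beta2^{-j}/4$.

With probability at least $1-\beta$, therefore, $A_j<R_j/8$ and $B_j<R_{j+1}/2$ for all $j\le J$. Assume this. Every test rejected at level $j+1$ is counted by $B_j$ or by $A_{j+1}$. That level thus makes fewer than $R_{j+1}$ rejections, and there is no abort. Next, $B_J<1/2$, so every accepted test has $\phi(D)\le a_{J+1}<3\kappa$. Finally, the number of rejected tests with $\phi(D)\le2\kappa$ is at most $\sum_jA_j<\sum_jR_j/8\le R/2$.

\emph{Parts 2 and 3.} Fix a transcript. It determines which tests belong to which epoch, and $\SV$ responds as recorded exactly when each threshold lies in a certain interval. The thresholds are independent, so each epoch contributes one factor to $p_z(y)$. An epoch with no rejection and final sum $W$ contributes $(1+W)^{-2}$. An epoch that ends by rejecting a test of weight $w=W-W^-$ contributes
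\begin{equation}\label{eq:epoch}
\frac1{(1+W^-)^2}-\frac1{(1+W)^2}=\frac{w\,(2+W^-+W)}{(1+W^-)^2(1+W)^2}.
\end{equation}

At level $j$, every weight has a $\lambda_j$-Lipschitz logarithm as a function of $z$. The same holds for any sum of weights and positive constants. Each factor therefore has slope at most $6\lambda_j$.

Now suppose the tests are $\kappa$-smooth, and differentiate in a direction $v$ with $\|v\|_1=1$. Every weight is log-convex, and sums and products of log-convex functions are log-convex. The numerator on the right of~\eqref{eq:epoch} thus contributes no curvature. Since $\lambda_j\ge1/\kappa$, every weight satisfies $w''=(\lambda_j\phi''+\lambda_j^2\phi'^2)w\le2\lambda_j^2w$. It follows that
\[
\big(\log(1+W)\big)''\le\frac{W''}{1+W}\le2\lambda_j^2,
\]
however many tests the epoch contains, and likewise for $W^-$. Each factor therefore has curvature at most $8\lambda_j^2$.

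Finally, $\lambda_j=O((L+j)(5/4)^j/\kappa)$ and $(5/4)^2<2$. Summing over levels gives $\sum_jR_j\lambda_j=O(RL/\kappa)$ and $\sum_jR_j\lambda_j^2=O(RL^2/\kappa^2)$.
\end{proof}

\subsection{The Algorithm}

The procedure is given in Figure~\ref{fig:pmw}. One query may cause several updates, since the minimizer changes along with the public distribution $\nu$. Here and later, if $\SV$ stops before all queries are answered, the remaining ones receive arbitrary answers that do not depend on the input.

\begin{figure}[ht]
\begin{framed}
\noindent Input: $z\in\R^\cX$ and parameters $k,\gamma$ and $0<\beta\le1/2$. Set
\[
\kappa=\frac\gamma6,\qquad R=\Big\lceil\frac{2(\log|\cX|+1)}{\kappa^2}\Big\rceil,\qquad r=\log\frac2\beta,\qquad\varsigma^2=\frac{\kappa^2}{8r}.
\]
Start $\SV(k+R,R,\kappa,\beta/2)$. Let $\nu$ be uniform on $\cX$. For each query $(\Theta,\ell)$, repeat:
\begin{enumerate}
\item Compute a minimizer $\hat\theta$ of $\ell_\nu$ over $\Theta$, and let $f(x)=\nabla\ell(\hat\theta;x)$.
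\item Give $\SV$ the test $\phi(z)=\sqrt{\kappa^2+\|f(z)-f(\nu)\|^2}$.
\item If it is accepted, answer $\hat\theta$ and move to the next query.
\item Otherwise publish $u=f(z)-f(\nu)+g$, where $g\sim\mathcal N(0,\varsigma^2I_d)$. Replace $\nu$ by the distribution proportional to $\nu(x)\exp\ip{u}{f(x)}$.
\end{enumerate}
\end{framed}
\vspace{-4mm}
\caption{Online multiplicative weights for CM queries.}
\label{fig:pmw}
\end{figure}

\subsection{Accuracy Analysis}

We analyze the procedure on the input $z=D$. Write $\Delta=f(D)-f(\nu)$ for the discrepancy in the current iteration.

\begin{claim}\label{clm:accept}
If $\phi(D)\le3\kappa$, then $\err_\ell(D,\hat\theta)\le\alpha$.
\end{claim}

\begin{proof}
Since $\hat\theta$ minimizes $\ell_\nu$,
\begin{equation}\label{eq:opt}
\ip{f(\nu)}{\theta-\hat\theta}\ge0\qquad\text{for all }\theta\in\Theta.
\end{equation}
Together with strong convexity, this gives
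\[
\ell_D(\hat\theta)-\ell_D(\theta)\le\ip{f(D)}{\hat\theta-\theta}-\tfrac\sigma2\|\hat\theta-\theta\|^2\le\|\Delta\|\,\|\hat\theta-\theta\|-\tfrac\sigma2\|\hat\theta-\theta\|^2.
\]
We have $\|\Delta\|\le3\kappa=\gamma/2$. If $\sigma\le\alpha$, the right side is at most $2\|\Delta\|\le\gamma=\alpha$. Otherwise it is at most $\|\Delta\|^2/(2\sigma)\le\alpha/8$.
\end{proof}

It remains to bound the number of updates. Let $\Delta_i$ be the discrepancy at the $i$th update.

\begin{claim}\label{clm:potential}
With probability at least $1-\beta/2$, for every $t$ up to the number of updates,
\[
\sum_{i\le t}\Big(\frac{\|\Delta_i\|^2}2-\frac{\kappa^2}4\Big)\le\log|\cX|+1.
\]
\end{claim}

\begin{proof}
Let $\Phi_t=\mathrm{KL}(D\|\nu)$ after $t$ updates, so that $\Phi_t\ge0$ and $\Phi_0\le\log|\cX|$. Condition on everything before the noise of update $t$ is drawn. With $\nu$ the distribution before this update,
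\[
e^{\Phi_t-\Phi_{t-1}}=\E_{x\sim\nu}\exp\ip{\Delta_t+g}{f(x)-f(D)}.
\]
Take the $L^r$ norm with respect to $g$. Since $\|f(x)-f(D)\|\le2$, the norm of $\exp\ip{g}{f(x)-f(D)}$ is at most $e^{2r\varsigma^2}=e^{\kappa^2/4}$. By Minkowski's inequality,
\[
\big\|e^{\Phi_t-\Phi_{t-1}}\big\|_{L^r}\le e^{\kappa^2/4}\,e^{-\|\Delta_t\|^2}\,\E_{x\sim\nu}\exp\ip{\Delta_t}{f(x)-f(\nu)}\le e^{\kappa^2/4-\|\Delta_t\|^2/2}.
\]
The last step is Hoeffding's lemma, using $|\ip{\Delta_t}{f(x)}|\le\|\Delta_t\|$. Hence
\[
\exp\Big(r\Big[\Phi_t-\Phi_0+\sum_{i\le t}\big(\|\Delta_i\|^2/2-\kappa^2/4\big)\Big]\Big),
\]
stopped at the last update, is a nonnegative supermartingale that starts at $1$. It ever exceeds $e^r$ with probability at most $e^{-r}=\beta/2$.
\end{proof}

\begin{lemma}\label{lem:accuracy}
On input $D$, the procedure of Figure~\ref{fig:pmw} is $(\alpha,\beta)$-accurate for $k$ queries from $\cL_{d,\sigma}$.
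\end{lemma}

\begin{proof}
Assume the events of Theorem~\ref{thm:sv}(1) and Claim~\ref{clm:potential}. Suppose there are $R$ rejections, each followed by its update. More than $R/2$ of them have $\phi(D)>2\kappa$, that is, $\|\Delta_i\|^2>3\kappa^2$. The sum in Claim~\ref{clm:potential} then exceeds $3R\kappa^2/4-R\kappa^2/4\ge\log|\cX|+1$, a contradiction.

So there are fewer than $R$ rejections and fewer than $k+R$ tests, and $\SV$ does not abort. Every query is therefore answered after an accepted test, and Claim~\ref{clm:accept} applies.
\end{proof}

\subsection{Privacy Analysis}\label{sec:privacy}

The next lemma converts curvature into privacy. Its second part is Zou's smoothing principle~\cite{Zou26}. We include a proof because we need it for interactive procedures with continuous messages.

\begin{lemma}\label{lem:curv}
Suppose a procedure has curvature $\Lambda$, and let $0<\beta\le1/2$.
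\begin{enumerate}
\item If $\delta>0$ and $n\ge4\sqrt{\Lambda\log(1/\delta)}/\eps$, then running it on $D$ is $(\eps,\delta)$-differentially private.
\item Let $\pi=\beta/|\cX|$ and $s=\sqrt{\Lambda\log(1/\pi)}$. Draw $Z\in\R^\cX$ once, secretly, with independent coordinates. Each coordinate is $0$ with probability $1-\pi$ and otherwise has density $\frac s2e^{-s|t|}$. If $n\ge8s/\eps$, then running the procedure on $D+Z$ is $(\eps,0)$-differentially private. Moreover, $Z=0$ with probability at least $1-\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Part 1.} Let $D,D'$ be adjacent, let $\rho=2\Lambda/n^2$, and let $\psi(t)=\log p_{D+t(D'-D)}(y)$. The function $\psi(t)+\rho t^2$ is convex, so for $t>1$,
\[
\psi(0)+t(\psi(1)-\psi(0))\le\psi(t)+\rho t(t-1).
\]
Exponentiating and integrating over $y$ gives $\int p_{D'}^tp_D^{1-t}\le e^{\rho t(t-1)}$ for all $t>1$. This is the definition of $\rho$-zero-concentrated privacy, which implies $(\rho+2\sqrt{\rho\log(1/\delta)},\delta)$-differential privacy~\cite[Proposition 1.3]{BS16}. By the assumption on $n$, the first parameter is at most $\eps/8+\eps/\sqrt2<\eps$.

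\emph{Part 2.} Fix $y$, a coordinate $x$ and a vector $z$. Let $q(t)=p_{z+te_x}(y)$, and define
\[
G(t)=\int\frac s2e^{-s|u|}q(t+u)\,du,\qquad\bar q=(1-\pi)q+\pi G.
\]
Differentiating the kernel shows that $|G'|\le sG$. We claim that at every point, either $|q'|\le4sq$ or $|q'|\le s\pi G$.

Suppose $(\log q)'(t)=a=\omega s$ with $\omega>4$; the negative case is symmetric. For $0\le u\le a/(2\Lambda)$, the curvature bound gives
\[
e^{-su}q(t+u)\ge q(t)\,e^{(a-s)u-\Lambda u^2/2}\ge q(t)\,e^{au/2}.
\]
Integrating over this range,
\[
G(t)\ge\frac{q(t)}\omega\big(\pi^{-\omega^2/4}-1\big)\ge\frac{\omega q(t)}\pi.
\]
The last step uses $\pi\le1/e$ and $e^{\omega^2/4-1}\ge\omega^2+1$ for $\omega\ge4$. Thus $q'(t)=\omega sq(t)\le s\pi G(t)$, as claimed.

It follows that $|\bar q'|\le4s(1-\pi)q+2s\pi G\le4s\bar q$. Now condition on all coordinates of $Z$ other than $Z_x$. Changing coordinate $x$ of the input by $1/n$ changes the conditional density of $y$ by a factor of at most $e^{4s/n}$. The same bound holds after averaging over the other coordinates. Adjacent histograms differ by two such changes, which gives the factor $e^{8s/n}\le e^\eps$. The last assertion is a union bound.
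\end{proof}

In Figure~\ref{fig:pmw} we have $R=\Theta(T)$. The tests are $\kappa$-smooth by~\eqref{eq:smooth}, and the Gaussian messages contribute curvature at most $R/\varsigma^2$. By Theorem~\ref{thm:sv}(3), the whole procedure has curvature
\begin{equation}\label{eq:pmwcurv}
O\left(\frac T{\gamma^2}\log^2\frac{2+k/T}\beta\right).
\end{equation}
Apply Lemmas~\ref{lem:accuracy} and~\ref{lem:curv} with $\beta/2$ in place of $\beta$, using whichever part of Lemma~\ref{lem:curv} needs fewer records. This proves the following theorem.

\begin{theorem}\label{thm:pmw}
There is an absolute constant $C$ with the following property. For every $d$ and every $0<\beta\le1/2$, there is an $(\eps,\delta)$-differentially private algorithm that is $(\alpha,\beta)$-accurate for $k$ adaptively chosen queries from $\cL_{d,\sigma}$ whenever
\[
n\ge C\cdot\frac{\sqrt{\log|\cX|\cdot\min\{\log(1/\delta),\log(|\cX|/\beta)\}}}{\eps\gamma^2}\cdot\log\frac{2+k/T}\beta.
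\]
\end{theorem}

\section{Few Queries in Low Dimension}

When $kd<T$, it is better to solve each query separately. Making each solution fail with probability $\beta/k$ could cost logarithmic factors in $k$. We instead use solvers that succeed with constant probability and let $\SV$ check their answers.

\begin{lemma}\label{lem:low}
For every $0<\beta\le1/2$, there are two procedures that are $(\alpha,\beta)$-accurate on input $D$ for $k$ queries from $\cL_{d,\sigma}$. One has curvature $O(kd\log^3(1/\beta)/\gamma^2)$. The other has slope $O(kd\log^2(1/\beta)/\gamma)$.
\end{lemma}

\subsection{Lipschitz and Bounded Loss Functions}

We first prove the lemma for $\sigma\le\alpha$, where $\gamma=\alpha$. Let $\kappa=\alpha/6$. An \emph{attempt} at a query publishes some messages, which determine a candidate $\hat\theta$ and a test $\phi$. We require that, on input $D$ and given any past,
\begin{equation}\label{eq:attempt}
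\err_\ell(D,\hat\theta)\le2\phi(D)\ \text{ always},\qquad\Pr[\phi(D)>2\kappa]\le1/4.
\end{equation}
Let $K=6k+\lceil72\log(2/\beta)\rceil$ and run $\SV(K,K,\kappa,\beta/2)$. For each query, make attempts until a test is accepted, and answer with its candidate.

Assume the event of Theorem~\ref{thm:sv}(1). Accepted candidates have error at most $6\kappa=\alpha$. If some query is left unanswered, then $K$ attempts were made and more than $5K/6$ were rejected. More than $K/3$ of them then had $\phi(D)>2\kappa$. By~\eqref{eq:attempt} and the Azuma--Hoeffding inequality, this last event has probability at most $e^{-K/72}\le\beta/2$. So the procedure is accurate.

Since $K=O(k\log(1/\beta))$, Theorem~\ref{thm:sv} reduces the lemma to constructing two kinds of attempt. One should have curvature $O(d/\kappa^2)$ and a $\kappa$-smooth test, and the other should have slope $O(d/\kappa)$. We use the two solvers of~\cite{BST14}.

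\paragraph{Noisy gradient descent.}
Let $B=\lceil49/\kappa^2\rceil$ and $\eta=\sqrt{2/B}$, and fix $\theta_1\in\Theta$. For $i=1,\dots,B$, let $f_i(x)=\nabla\ell(\theta_i;x)$ and publish $u_i=f_i(z)+g_i$, where $g_i\sim\mathcal N(0,I_d/d)$. Let $\theta_{i+1}$ be the projection of $\theta_i-\eta u_i$ onto $\Theta$. These messages have curvature $Bd=O(d/\kappa^2)$. The candidate is $\hat\theta=\frac1B\sum_i\theta_i$.

For every $\theta\in\Theta$, we have $\|\theta_{i+1}-\theta\|^2\le\|\theta_i-\theta\|^2-2\eta\ip{u_i}{\theta_i-\theta}+\eta^2\|u_i\|^2$. Summing gives
\[
\frac1B\sum_i\ip{u_i}{\theta_i-\theta}\le\rho:=\frac2{\eta B}+\frac\eta{2B}\sum_i\|u_i\|^2.
\]
The quantity $\rho$ is public. Treating the $u_i$ and $\theta_i$ as fixed, define a $\kappa$-smooth test by
\[
2\phi(z)=\rho+\frac1B\sum_i\ip{f_i(z)-u_i}{\theta_i}+\sqrt{\kappa^2+\Big\|\frac1B\sum_i(f_i(z)-u_i)\Big\|^2}.
\]
By convexity and $\|\theta\|\le1$,
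\[
\ell_D(\hat\theta)-\ell_D(\theta)\le\frac1B\sum_i\ip{f_i(D)}{\theta_i-\theta}\le2\phi(D).
\]
On input $D$ we also have $2\phi(D)\le\kappa+Y$, where $Y=\rho+|\frac1B\sum_i\ip{g_i}{\theta_i}|+\|\frac1B\sum_ig_i\|$. Here $\E\|u_i\|^2\le2$, and the last two terms are norms of averages of martingale differences with second moments at most $1$. So $\E Y\le(2\sqrt2+2)/\sqrt B<3\kappa/4$, and Markov's inequality gives~\eqref{eq:attempt}.

\paragraph{The exponential mechanism.}
The function $\err_\ell(D,\theta)=\max_{\theta'}(\ell_D(\theta)-\ell_D(\theta'))$ is $2$-Lipschitz in $D$. Let $\lambda=d/\kappa$. Publish a candidate $\hat\theta\in\Theta$ with density proportional to $\exp(-\lambda\,\err_\ell(D,\theta))$, with respect to Lebesgue measure on the affine hull of $\Theta$. This has slope $4\lambda=O(d/\kappa)$. Use the test $\phi(D)=\err_\ell(D,\hat\theta)/2$.

Let $F(t)=\int_\Theta\exp(-t\lambda\,\err_\ell(D,\theta))\,d\theta$. For $t\ge1$, shrink $\Theta$ by a factor $t$ towards a minimizer. By convexity, $F(t)\ge t^{-d}F(1)$. Differentiating at $t=1$ gives the standard bound $\E\,\err_\ell(D,\hat\theta)\le d/\lambda=\kappa$. Again Markov's inequality gives~\eqref{eq:attempt}.

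\subsection{Strongly Convex Loss Functions}

For $\sigma>\alpha$ we use localization, as in~\cite{FKT20}. Let $I$ be the least integer with $4^{-I}\le\alpha/\sigma$. For $i=0,\dots,I$, run a separate copy of either procedure above, with error $\alpha_i=\sigma2^{-i}/8$ and failure probability $\beta2^{-(I-i+1)}$.

Given a query, set $c_0=0$. For $i=0,\dots,I$, let $\Theta_i$ be the set of points of $\Theta$ within distance $2^{-i}$ of $c_i$. Give copy $i$ the loss $\xi\mapsto2^i\ell(c_i+2^{-i}\xi;x)$ on the domain $2^i(\Theta_i-c_i)$, which belongs to $\cL_{d,0}$. Let $c_{i+1}\in\Theta_i$ be the point corresponding to its answer. The final answer is $c_{I+1}$.

With probability at least $1-\beta$, all copies are accurate. Suppose the minimizer $\theta^*$ of $\ell_D$ lies in $\Theta_i$, as it does for $i=0$. Then $\err_\ell(D,c_{i+1})\le\sigma4^{-i}/8$. By strong convexity $\|c_{i+1}-\theta^*\|\le2^{-i-1}$, so $\theta^*\in\Theta_{i+1}$. By induction, the final error is at most $\sigma4^{-I}/8\le\alpha$.

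The curvatures or slopes of the copies add. Since $\alpha_i=2^{I-i}\alpha_I$ and $\alpha_I\ge\gamma/16$, the sum is dominated by its last term up to a constant factor. This completes the proof of Lemma~\ref{lem:low}.

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 1]
By~\eqref{eq:pmwcurv} and Lemma~\ref{lem:low}, there is an $(\alpha,\beta/2)$-accurate procedure whose curvature satisfies
\[
\sqrt\Lambda=O_\beta\Big(\gamma^{-1}\min\big\{\sqrt{kd},\ \sqrt T\log(2+k/T)\big\}\Big).
\]
If $h$ equals $\log(1/\delta)$ or $\log|\cX|$, apply the corresponding part of Lemma~\ref{lem:curv}. Otherwise $h=kd\le\log|\cX|\le T$, so $N=\Theta(kd/(\eps\gamma))$. In this case use the second procedure of Lemma~\ref{lem:low}.
\end{proof}

\section{A Matching Lower Bound}

Assume the hypotheses of Theorem~\ref{thm:main}(2). Fix an $(\eps,\delta)$-differentially private algorithm that is $(\alpha,10^{-3})$-accurate on datasets of size $n$. All queries in this section are fixed in advance.

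\subsection{Reduction to Linear Objectives}

Let $f$ map $\cX$ to the unit ball of $\R^d$, and let $\rho=\alpha/\gamma\le1$. On the ball of radius $\rho$, the loss
\[
\ell(\theta;x)=\tfrac\sigma2\|\theta\|^2-\tfrac12\ip\theta{f(x)}
\]
belongs to $\cL_{d,\sigma}$, and its quadratic term lies in $[0,\alpha/2]$. An answer $\theta$ with error at most $\alpha$ therefore gives a vector $\xi=\theta/\rho$ in the unit ball such that
\begin{equation}\label{eq:lin}
\ip\xi{f(D)}\ge\|f(D)\|-3\gamma.
\end{equation}
We call this \emph{asking $f$}. If $f$ is scalar and $|f(D)|>3\gamma$, then $\xi$ has the sign of $f(D)$. The rest of the proof uses only~\eqref{eq:lin}.

\begin{claim}\label{clm:two}
$n>1/(4\eps\gamma)$.
\end{claim}

\begin{proof}
Let $f$ take the values $1,-1,0$ at three points $x_+,x_-,\star$. Let $D_\pm$ consist of $r=\lceil4\gamma n\rceil$ copies of $x_\pm$ and $n-r$ copies of $\star$. The sign of $\xi$ distinguishes the two datasets, so group privacy gives $0.999\le e^{r\eps}(0.001+r\delta)$. The hypotheses imply $\log|\cX|>23$, and hence $\delta\le\eps/500$. The inequality is then false if $r\eps\le2$. Thus $4\gamma n>r-1>1/\eps$.
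\end{proof}

\subsection{The Hard Instances}

\begin{lemma}\label{lem:hard}
Let $L,m,b,s,r$ be positive integers, with $m$ a power of two. Suppose that
\begin{itemize}
\item[(a)] $Lm2^b<|\cX|$ and $400\gamma\sqrt m\le1$;
\item[(b)] either $L=1$ and $mb\le kd$, or $2^Lmb\le k$;
\item[(c)] $1500^2s^2Q<b$, where $Q=2r\eps+2+4bre^{r\eps}\delta$.
\end{itemize}
Then $n>Lsr\sqrt m/(200\gamma)$.
\end{lemma}

\begin{proof}
Suppose not. Put $n_0=Lmsr$ and $\zeta=n_0/(n\sqrt m)$. We may assume that
\[
n_0\le n\qquad\text{and}\qquad\zeta\ge200\gamma.
\]
If $n_0\le n$, the second inequality is our supposition. Otherwise, repeatedly halve $m$ or decrease one of $L,s,r$ by one, keeping them positive integers, until $n_0\le n$. This preserves (a)--(c), and each step reduces $n_0$ by a factor of at most two. At the end $n_0/n>1/2$, so $\zeta\ge200\gamma$ by (a).

\paragraph{The dataset.}
By (a), we can identify $([L]\times[m]\times\{\pm1\}^b)\cup\{\star\}$ with a subset of $\cX$. For each \emph{group} $g=(l,i)\in[L]\times[m]$, independently draw $\mu_g$ uniformly from $[-1,1]^b$. Then draw independent vectors $y_{g,1},\dots,y_{g,s}\in\{\pm1\}^b$, each with independent coordinates and mean $\mu_g$. Let $\bar y_g$ be their average. The dataset contains $r$ copies of each record $(g,y_{g,t})$ and $n-n_0$ copies of $\star$.

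Let $H$ be an $m\times m$ Hadamard matrix and let $M=Lmb$. Define
\[
c_{l,j,a}=\frac1{\sqrt m}\sum_{i\in[m]}H_{ji}\,\bar y_{(l,i),a}\qquad(l\in[L],\ j\in[m],\ a\in[b]).
\]
The map $\bar y\mapsto c$ is orthogonal, so $\|c\|^2\le M$. The entries of $\bar y$ are independent, identically distributed and symmetric. Their second moment $v$ lies in $[1/3,1]$, and their fourth moment is at most $v\le3v^2$. Each entry of $c$ therefore has second moment $v$ and fourth moment at most $3v^2$. By H\"older's inequality,
\begin{equation}\label{eq:c}
\E|c_{l,j,a}|\ge\sqrt{v/3}\ge1/3.
\end{equation}
For $\omega\in\{\pm1\}^L$, let $q_{\omega,j,a}(l,i,y)=\omega_lH_{ji}y_a$, and let $q_{\omega,j,a}$ vanish on the rest of $\cX$. Then
\[
q_{\omega,j,a}(D)=\frac\zeta L\sum_l\omega_lc_{l,j,a}.
\]

\paragraph{The answers correlate with $c$.}
From the answers we construct a vector $\hat c$ that always satisfies $\|\hat c\|^2\le M$. We also define a function $V\ge-M$ of the dataset such that $\E V\ge M/432$, and $\ip{\hat c}c\ge V$ whenever all answers are accurate.

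In the first case of (b), partition the $mb$ pairs $(j,a)$ into at most $k$ sets $G$, each of size at most $d$. For each $G$, ask $f=(q_{1,j,a})_{(j,a)\in G}/\sqrt{|G|}$, and let $\hat c_G=\sqrt{|G|}\,\xi$. Here we pad $f$ with zeros and ignore the corresponding coordinates of $\xi$. By~\eqref{eq:lin},
\[
\ip{\hat c_G}{c_G}\ge\sqrt{|G|}\,\|c_G\|-3\gamma|G|/\zeta\ge\|c_G\|_1-3|G|/200.
\]
So we can take $V=\|c\|_1-3M/200$, by~\eqref{eq:c}.

In the second case, ask the scalar function $f=\frac12(q_{\omega,j,a}-\zeta/8)$ for every $(\omega,j,a)$. For each $(j,a)$, let $\hat c_{\cdot,j,a}$ be any $\omega$ whose answer is positive, or $0$ if there is none. Suppose the answers are accurate. Since $\zeta\ge200\gamma$, an answer has the sign of $\frac1L\sum_l\omega_lc_{l,j,a}-\frac18$ whenever this difference exceeds $0.03$ in absolute value. Thus any chosen $\omega$ has $\sum_l\omega_lc_{l,j,a}\ge L/12$. Also, some $\omega$ is chosen whenever
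\[
S_{j,a}:=\frac1L\sum_l|c_{l,j,a}|\ge\frac16.
\]
We have $\E S_{j,a}\ge1/3$ and $\E S_{j,a}^2\le1$. By the Paley--Zygmund inequality, $\Pr[S_{j,a}\ge1/6]\ge1/36$. So we can take $V=\frac L{12}\,\#\{(j,a):S_{j,a}\ge1/6\}$.

In both cases $\ip{\hat c}c\ge-M$ always, and the failure probability is at most $10^{-3}$ on each dataset. Hence $\E\ip{\hat c}c\ge0.999\,\E V-0.001M\ge M/1000$. Inverting the orthogonal map turns $\hat c$ into a differentially private array $\hat\mu=(\hat\mu_g)_g$ with
\[
\|\hat\mu\|^2\le M,\qquad\E\ip{\hat\mu}{\bar y}\ge M/1000.
\]

\paragraph{Correlation contradicts privacy.}
Given the dataset, $\hat\mu$ is independent of $\mu$. By Laplace's rule of succession, the conditional mean of $\mu_g$ is $\frac s{s+2}\bar y_g$. Therefore
\begin{equation}\label{eq:fp}
\sum_{g,t}\E\ip{\hat\mu_g}{y_{g,t}-\mu_g}=\frac{2s}{s+2}\,\E\ip{\hat\mu}{\bar y}\ge\frac M{1500}.
\end{equation}

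Fix $(g,t)$. Let $U=\ip{\hat\mu_g/\|\hat\mu_g\|}{y_{g,t}-\mu_g}$, with $U=0$ if $\hat\mu_g=0$. Note that $U^2\le4b$. Define $U'$ in the same way, but run the algorithm after replacing the $r$ copies of this record by $\star$. In that run the output is independent of $y_{g,t}$ given $\mu$, so Hoeffding's inequality gives $\Pr[U'>u]\le e^{-u^2/2}$ for $u>0$. By group privacy, $\Pr[U>u]\le e^{r\eps}(e^{-u^2/2}+r\delta)$. Hence
\[
\E\max\{U,0\}^2=\int_0^{4b}\Pr[U>\sqrt w]\,dw\le2r\eps+2+4bre^{r\eps}\delta=Q.
\]
By Cauchy--Schwarz over the $Lm$ groups, the left side of~\eqref{eq:fp} is at most $s\sqrt{M\cdot LmQ}=sM\sqrt{Q/b}$. This contradicts (c).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}, Part 2}

Let $b=\min\{kd,\lfloor\frac12\log_2|\cX|\rfloor\}$. Then $1\le h\le3b$ and $b\le\log|\cX|$.

Suppose first that $b<10^9$. Then either $kd$ or $|\cX|$ is bounded by an absolute constant. In the latter case $k$ and $1/\gamma$ are bounded too, by the hypothesis on $|\cX|$. Either way $N=O(1/(\eps\gamma))$, and Claim~\ref{clm:two} suffices.

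Now let $b\ge10^9$. Put $\eta=10^{-9}$ and
\[
r=\Big\lceil\frac{\eta h}\eps\Big\rceil,\qquad s=\left\lfloor\frac1{6000}\sqrt{\frac b{\eta h+1}}\right\rfloor.
\]
Since $\eta h+1\le4\eta b$, we have $s\ge1$, and therefore $sr=\Omega(\sqrt{bh}/\eps)$. Also $r\eps\le\eta h+1$ and $e^{\eta h}\delta\le\sqrt\delta\le\eps/b$. It follows that
\[
Q\le(2+4e)(\eta h+1)+2\le15(\eta h+1),
\]
so (c) holds.

Let $m_0=(400\gamma)^{-2}\ge1$. We will choose $m\le m_0$ and $L\le\log_2(2k)$. Then $Lm<\sqrt{|\cX|}$ and $2^b\le\sqrt{|\cX|}$, so (a) holds. Provided (b) holds as well, Lemma~\ref{lem:hard} gives
\[
n=\Omega\Big(\frac{\sqrt h}{\eps\gamma}\cdot L\sqrt{mb}\Big).
\]

If $k\le4T$, take $L=1$ and let $m$ be the largest power of two not exceeding $\min\{m_0,kd/b\}$. Then (b) holds and $mb=\Omega(\min\{T,kd\})$. Since $\log(2+k/T)=O(1)$, this gives $n=\Omega(N)$.

If $k>4T$, then $b=\Theta(\log|\cX|)$. Let $m$ be the largest power of two not exceeding $m_0$, and take $L=\lfloor\log_2(k/T)\rfloor$. Now $\Omega(T)\le mb\le T$, so (b) holds. Since $L=\Omega(\log(2+k/T))$, we again get $n=\Omega(N)$. \qed

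\section{Applications and Discussion}

\subsection{Linear Queries}

\begin{proof}[Proof of Corollary~\ref{cor:linear}]
For $q:\cX\to[-1,1]$, the loss $\frac14(\theta-q(x))^2$ on $[-1,1]$ belongs to $\cL_{1,1/2}$. The error of an answer $\theta$ is $\frac14(\theta-q(D))^2$. Applying Theorem~\ref{thm:main}(1) with error $\alpha^2/4$, for which $\gamma=\alpha/\sqrt8$, gives the upper bound. Conversely, the sign of an estimate of $f(D)$ with error at most $\alpha$ satisfies~\eqref{eq:lin} with $\gamma=\alpha$. So the proof of the lower bound applies.
\end{proof}

\subsection{Running Time and Remaining Questions}

The algorithm of Theorem~\ref{thm:pmw} makes $O(k+T)$ iterations. Each uses one non-private minimization over a public distribution, $|\cX|$ gradient evaluations, and $O(d|\cX|+\log(2+T))$ operations on real numbers. Unlike the algorithm of~\cite{Ull15}, it needs no private single-query solver. Its running time is still polynomial in $|\cX|$, and~\cite{Ull15} explains the cryptographic obstacles to avoiding this.

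Two questions remain. The first is the optimal bound when $|\cX|$ is comparable to $\log k/\gamma^2$ or smaller. The second concerns other geometries. The oracle reduction of~\cite{Ull15} applies to any convex domain on which a private single-query solver is available, while our bounds use the Euclidean normalization. We do not know the optimal bound for an arbitrary norm.

\end{document}
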